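\documentclass[11pt]{amsart}

\usepackage{palatino}
\usepackage{parskip}
\usepackage{amsthm,amsfonts,amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exm}[thm]{Example}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcomm{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\cp}[1]{\CC\PP^{#1}}
\newcommand{\spc}{\mathfrak{s}}
\newcommand{\HM}{\widehat{HM}}

\title[Homology spheres of contact type]{Homology spheres of contact type\\ in four-space and the projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We show that infinitely many hyperbolic homology 3-spheres are hypersurfaces of contact type in the standard symplectic $\RR^4$. In fact, every Mazur manifold whose framing is sufficiently negative embeds in $\RR^4$ as a Weinstein domain. In the opposite direction, we show that a domain in $\RR^4$ with contact type boundary and $b_1=0$ has the integral homology of a point. Finally, we show that disjoint rational homology balls in $\cp{2}$ with arbitrary contact type boundaries satisfy a sharp inequality, whose equality case is the Markov equation.
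\end{abstract}

\maketitle

\section{Introduction}

\begin{dfn}
  A closed connected hypersurface $Y$ in a symplectic 4-manifold has {\em contact type} if $\omega|_Y=d\alpha$ for a contact form $\alpha$. A {\em convex domain} is a compact connected codimension-zero submanifold whose boundary is such a hypersurface, with $\alpha\wedge d\alpha$ positive for the boundary orientation. A {\em convex rational ball} is a convex domain with the rational homology of a point.
\end{dfn}

Evans and Smith \cite{ES} determined which of the rational homology balls $B_{p,q}$, the neighbourhoods of Lagrangian pinwheels, embed symplectically in $\cp{2}$. The answer matches the Hacking-Prokhorov classification of degenerations of $\cp{2}$ \cite{HP}: at most three balls embed disjointly, and their indices $p$ belong to a solution of the Markov equation
\begin{equation}\label{eq:markov}
  p_1^2+p_2^2+p_3^2=3p_1p_2p_3.
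\end{equation}
Their work was prompted by Koll\'ar's question \cite{Kollar} of how much of this algebraic geometry is really topology. Their proof collapses each ball to an orbifold point, so it depends on the boundary being a lens space.

One would like to know what happens for other Lagrangian cell complexes or, more generally, which rational homology spheres have contact type in $\cp{2}$. This problem has been pursued by W.~Chen \cite{Chen}. Its most basic case asks whether any rational homology sphere other than $S^3$ has contact type in $\RR^4$. The evidence has pointed to a negative answer. Nemirovski and Siegel \cite{NS} ruled out the circle bundle over $\RR\PP^2$ which embeds smoothly. Mark and Tosun \cite{MT1} ruled out all Seifert-fibred integral homology spheres other than $S^3$, although many of these also embed smoothly.

We show that the answer is positive, but that homology cannot tell the examples apart from $S^3$. We also find the form that the Markov equation takes when nothing is assumed about the boundaries. Recall that the first homology of the boundary of a rational homology ball has square order.

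\begin{thm}\label{thm:main}
  Give $\RR^4$ and $\cp{2}$ their standard symplectic forms.
  \begin{enumerate}
  \item[A.] (Theorem \ref{thm:mazur}, Corollary \ref{cor:hyperbolic}) Let $K\subset S^1\times S^2$ be any knot which generates the first homology. For every sufficiently negative framing, the contractible manifold obtained from $S^1\times B^3$ by attaching a 2-handle along $K$ has a Weinstein structure which embeds symplectically in $\RR^4$. In particular, infinitely many hyperbolic integral homology spheres have contact type in $\RR^4$.
  \item[B.] (Theorem \ref{thm:acyclic}) A convex domain $W\subset\RR^4$ with $b_1(W)=0$ has the integral homology of a point.
  \item[C.] (Theorem \ref{thm:inequality}) Let $W_1,\ldots,W_N\subset\cp{2}$ be disjoint convex rational balls. Write $|H_1(\partial W_i;\ZZ)|=p_i^2$, and let $\Delta$ be the order of the hyperplane class in $H^2(\coprod W_i;\ZZ)$. Then
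    \begin{equation}\label{eq:ineq}
      \sum_{i=1}^N(p_i^2-1)\geq 3(\Delta-1).
    \end{equation}
    Equality holds if and only if $\Delta=\prod p_i$ and, after inserting or deleting entries equal to $1$, the $p_i$ form a solution of \eqref{eq:markov}.
  \end{enumerate}
\end{thm}

\begin{cor}\label{cor:main}
  The following statements hold.
  \begin{enumerate}
  \item[A.] A simply-connected convex domain in $\RR^4$ is contractible.
  \item[B.] A rational homology sphere of contact type in $\RR^4$ is an integral homology sphere. If it is Seifert-fibred then it is $S^3$.
  \item[C.] Let $W_1,\ldots,W_N\subset\cp{2}$ be disjoint convex rational balls such that $H^2(W_i;\ZZ)$ is generated by the hyperplane class and has order $n_i$. Then
    \[n_1^2+\cdots+n_N^2\geq 3n_1\cdots n_N+N-3.\]
  \end{enumerate}
\end{cor}
\begin{proof}
  Part A follows from Theorem \ref{thm:main} B and Whitehead's theorem. Part B follows from Theorem \ref{thm:main} B, Lemma \ref{lma:r4} and the theorem of Mark and Tosun.

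  For part C, the exact sequence of $(W_i,\partial W_i)$ gives $p_i\leq n_i$. If a prime $\ell$ divides $n_i$ then $W_i$ carries a generator of $H_2(\cp{2};\ZZ/(\ell))$. Two such cycles must intersect, so the $n_i$ are pairwise coprime and $\Delta=\prod n_i$. Now apply \eqref{eq:ineq}.
\end{proof}

\begin{rmk}
  By a criterion of Duval, Sibony and Nemirovski, a strictly pseudoconvex, rationally convex domain in $\CC^2$ is a convex domain for a symplectic form isomorphic to the standard one (see \cite{CE2,MT1}). So such a domain is acyclic as soon as $b_1=0$. This is special to complex dimension two: in higher dimensions, Cieliebak and Eliashberg \cite{CE2} show that the only constraint on a rationally convex domain is the one on the indices of its handles.
\end{rmk}

\begin{rmk}\label{rmk:smooth}
  Evans and Smith ask whether their theorem can be proved by differential topology. Some extra hypothesis is needed, since Owens \cite{Owens} has found smooth embeddings of balls $B_{p,q}$ which have no symplectic counterpart. We prove that Theorem \ref{thm:main} C holds for {\em smoothly} embedded rational balls, provided that they miss a surface which has the degree and genus of a smooth algebraic curve (Theorem \ref{thm:smooth}). Symplectic geometry is used only to find this surface.
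\end{rmk}

\begin{rmk}
  The pinwheels associated to any Markov triple give equality in \eqref{eq:ineq}. For general Lagrangian cell complexes the inequality can be strict, and the bound $N\leq 3$ of \cite{ES} fails (Examples \ref{exm:cusp} and \ref{exm:four}).
\end{rmk}

\begin{rmk}
  Part A uses a flexibility phenomenon discovered by Dimitroglou Rizell \cite{DR}: a totally real concordance can be approximated by a Lagrangian one once its ends have been stabilised sufficiently often. We prove the form of this that we need by a different method, which deforms the Liouville form. Part B follows Mark and Tosun \cite{MT1} in applying naturality of the contact invariant to the exterior of the domain; the new input comes from the other $\mathrm{Spin}^c$ structures and from the action of $H_1$. In part C, our use of correction terms in the complement of a curve follows \cite{BCG,BHL}. For recent progress on Koll\'ar's questions in the algebraic setting, see \cite{JPP}.
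\end{rmk}

\begin{rmk}
  All the domains we construct in $\RR^4$ are contractible. We do not know whether an acyclic convex domain in $\RR^4$ can have nontrivial fundamental group.
\end{rmk}

Here is a sketch of the arguments. The knot $K$ in part A is smoothly concordant to $S^1\times\{\mathrm{pt}\}$. After corrugating the concordance, we can find a Liouville vector field which flows along it. This flow carries Legendrian approximations of $K$ to Legendrian approximations of $S^1\times\{\mathrm{pt}\}$. We lose control of the framing, but a handle attached along $S^1\times\{\mathrm{pt}\}$ yields a ball whatever its framing.

Parts B and C both compare a vanishing theorem coming from symplectic geometry with a nonvanishing theorem coming from reducible monopoles. In part C the outcome is a quasi-polynomial which behaves like the Hilbert function of a degeneration of $\cp{2}$, and which satisfies an analogue of Kodaira vanishing. The inequality says that it cannot have too many consecutive zeros.

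\subsection*{Outline}

Section \ref{sct:convex} collects the facts we need about convex domains and Weinstein handles, and gives some examples.

In Section \ref{sct:flex} we realise smooth concordances by Liouville flows and prove Theorem \ref{thm:main} A.

In Section \ref{sct:r4} we prove Theorem \ref{thm:main} B.

In Section \ref{sct:cp2} we construct a symplectic surface disjoint from a given collection of convex rational balls, and use it to prove Theorem \ref{thm:main} C.

\section{Convex domains}\label{sct:convex}

Homology and cohomology have integer coefficients unless we say otherwise.

\subsection{Extrinsic topology}

\begin{lma}\label{lma:r4}
  Let $Y\subset\RR^4$ be a hypersurface of contact type, let $W$ be the compact domain it bounds, and let $X$ be the complement of the interior of $W$ in a large ellipsoid. Then:
  \begin{enumerate}
  \item[(a)] $W$ is a convex domain;
  \item[(b)] the inclusions give $H_k(Y)\cong H_k(W)\oplus H_k(X)$ for $k=1,2$, and likewise in cohomology;
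  \item[(c)] $H_1(X)\cong H^2(W)$, $H_2(X)\cong H^1(W)$ and $H_3(W)=0$.
  \end{enumerate}
\end{lma}
\begin{proof}
  Let $\lambda_0$ be the radial primitive of $\omega$. The form $\alpha-\lambda_0|_Y$ is closed and $\omega$ is exact, so
  \[\int_Y\alpha\wedge d\alpha=\int_Y\lambda_0\wedge\omega=\int_W\omega^2>0.\]
  This proves (a). Parts (b) and (c) are the Mayer-Vietoris sequence and Alexander duality in $S^4$.
\end{proof}

\begin{lma}\label{lma:cp2}
  A rational homology sphere $Y\subset\cp{2}$ of contact type bounds a convex rational ball $W$, and $\alpha$ extends to a primitive of $\omega$ on a neighbourhood of $W$.
\end{lma}
\begin{proof}
  The hypersurface $Y$ separates, and by Mayer-Vietoris one side $W$ is a rational homology ball. The primitive extends because $H^2(W,Y;\RR)=0$, and convexity follows from Stokes's theorem.
\end{proof}

\subsection{Weinstein handles}\label{sct:handles}

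A {\em Liouville domain} is a compact manifold with a 1-form $\lambda$ such that $d\lambda$ is symplectic and the dual (Liouville) vector field points out along the boundary. We use three standard facts about the 4-dimensional case; see \cite{CE1,Weinstein} for the first two.
\begin{enumerate}
\item[(H1)] One can attach Weinstein 2-handles to a Liouville domain along any Legendrian link in its boundary, with framings one less than the contact framings. The result is a Liouville domain. The cores of the handles are Lagrangian discs tangent to the Liouville field.
\item[(H2)] Suppose that a Weinstein domain $W$ sits inside a Liouville domain, with the same Liouville form. Let $D$ be a union of disjoint Lagrangian discs in the exterior of $W$, tangent to the Liouville field, which meets $W$ exactly in a Legendrian link $\partial D\subset\partial W$. Then $W\cup D$ has a neighbourhood symplectomorphic to a Weinstein domain obtained by attaching handles to $W$ along $\partial D$.
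\item[(H3)] A Liouville domain diffeomorphic to $B^4$ embeds symplectically in $\RR^4$. Indeed, its boundary is the standard contact sphere \cite{Eliashberg}, so its completion is the standard $\RR^4$ \cite{Gromov}.
\end{enumerate}

\subsection{Examples in the projective plane}

\begin{exm}\label{exm:cusp}
  For $n\geq 2$, the curve $\{x^n=y^{n-1}z\}\subset\cp{2}$ is homeomorphic to a sphere. Its complement is therefore a rationally acyclic affine surface, whose second cohomology is $\ZZ/(n)$, generated by the hyperplane class. Truncating it gives a convex rational ball $A_n$, which is a neighbourhood of a Lagrangian skeleton. So every $n$ occurs, and not only the Markov numbers.

  If $2\leq n\leq n'\leq 2n$ then $n^2+n'^2+1<3nn'$. By Corollary \ref{cor:main} C, the images of any symplectic embeddings of $A_n$ and $A_{n'}$ in $\cp{2}$ must then intersect. When $n$ and $n'$ are coprime, this is not detected by intersection numbers.
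\end{exm}

\begin{exm}\label{exm:four}
  Consider the Markov triple $(2,5,29)$ and the polynomial
  \[f=x_3(x_1^{25}+x_2^4)+x_1^{204}x_2^5\]
  of degree $941$ on $\CC\PP(4,25,841)$. In the coordinates $u=x_1^{25}/x_2^4$ and $v=x_1^{204}x_2/x_3$ on the dense torus, the curve $\{f=0\}$ is the pair of pants $1+u+v=0$. Its punctures are filled by the three orbifold points. So this curve is homeomorphic to a sphere, and its complement is a smooth, rationally acyclic affine surface. The complement has the connected cyclic cover $\{f=1\}$, so its first homology is nonzero.

  Truncate this affine surface, and replace small neighbourhoods of the orbifold points by the balls $B_{p,q}$. This turns the orbifold into $\cp{2}$ (see \cite[Section 2.1]{ES}). We obtain four disjoint convex rational balls, none of which is acyclic.
\end{exm}

\section{Concordances and Liouville flows}\label{sct:flex}

\subsection{Standing notation}

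Let $(M,\alpha)$ be a closed contact 3-manifold, and equip $\RR\times M$ with $\lambda=e^t\alpha$, $\omega=d\lambda$ and a product metric. Let $C$ be a finite union of circles, and write $(r,s)$ for coordinates on $\RR\times C$. Subscripts $r$ and $s$ denote partial derivatives.

A {\em concordance} is a proper embedding $a\colon\RR\times C\to\RR\times M$ such that $a(r,s)=(r,k_\pm(s))$ for $\pm r\gg0$. The links $k_\pm\colon C\to M$ are its {\em ends}; they need not be Legendrian or transverse. To {\em modify} a concordance is to replace it by one whose ends are smoothly isotopic to the original ends.

A function on $\RR\times C$ is {\em cylindrical} if it is independent of $r$ for $r\gg0$ and for $r\ll0$. A vector field along $a$ is cylindrical if it is translation-invariant and tangent to $M$ on these two regions. Estimates on cylindrical objects are automatically uniform. We define a function $g=g^a$ by
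\[a^*\omega=e^rg\,dr\wedge ds.\]
On the ends $g=\alpha(k_\pm')$, so $g$ is cylindrical.

A cylindrical vector field $\nu$ along $a$ is {\em positive} if $\omega(a_r,\nu)>0$, and {\em normalised} if $\omega(a_r,\nu)=e^r$. On the ends, positivity means $\alpha(\nu)>0$. This is an open and convex condition, so positive fields exist, and they can be normalised by rescaling.

\subsection{Corrugations}

Given a normalised field $\nu$ and a cylindrical function $u$, put
\[a^u=\exp_a(u\nu).\]
Suppose that $u$ is supported in a fixed closed set, translation-invariant on the ends, on which $\nu$ is nowhere tangent to $a$. The map $(r,s,y)\mapsto\exp_{a(r,s)}(y\nu)$ is an embedding near this set for small $y$. Hence $a^u$ is a modification of $a$ whenever $\sup|u|$ is small enough, whatever the size of the derivatives of $u$. By the chain rule,
\begin{equation}\label{eq:corr}
  g^{a^u}=g+u_s+P(r,s,u,u_r,u_s),
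\end{equation}
where $P$ is smooth, is independent of $r$ on each end, and vanishes when $u=u_r=0$.

\begin{lma}\label{lma:field}
  After modifying $a$, there is a positive vector field which is nowhere tangent to $a$.
\end{lma}
\begin{proof}
  Choose a generic positive field $\nu$, and normalise it. Its image $\bar\nu$ in the normal bundle has no zeros on the ends, where it is a generic section of a plane bundle over a link. So it has finitely many zeros $z_j=(r_j,s_j)$, and we may assume that the $s_j$ are distinct. At $z_j$, the vector $\nu$ is tangent to $a$ and $\omega(a_r,\nu)>0$, so $g(z_j)\neq 0$. Let $\epsilon_j$ be the sign of $g(z_j)$.

  We first arrange that $g$ has no zeros on the rays $\ell_j=[r_j,\infty)\times\{s_j\}$. Choose $\delta>0$ so that $\epsilon_jg>0$ on $[r_j,r_j+2\delta]\times\{s_j\}$. Let $\chi_j\colon\RR\to[0,1]$ be a smooth function equal to $0$ for $r\leq r_j+\delta$ and to $1$ for $r\geq r_j+2\delta$. Let $\psi$ be supported in $(-1,1)$, with $\psi(0)=0$ and $\psi'(0)=R>\sup|g|$. Set
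  \[u=\frac1n\sum_j\epsilon_j\chi_j(r)\psi(n(s-s_j)).\]
  For large $n$ this is supported in a fixed union of half-strips which avoids the zeros of $\bar\nu$, so $a^u$ is a modification of $a$. On $\ell_j$ we have $u=u_r=0$, so \eqref{eq:corr} gives $g^{a^u}=g+\epsilon_j\chi_jR$ there. This has sign $\epsilon_j$.

  Consider the field $\nu^u=\partial_y\exp_a(y\nu)|_{y=u}$ along $a^u$. Up to errors of order $1/n$, the triple $(a^u_r,a^u_s,\nu^u)$ equals $(a_r,a_s+u_s\nu,\nu)$, and $u_s$ is bounded independently of $n$. So for large $n$ the field $\nu^u$ is positive, and it is tangent to $a^u$ only at the points $z_j$. Rename $a^u$ and $\nu^u$ as $a$ and $\nu$.

  Now choose disjoint half-strip neighbourhoods of the rays $\ell_j$ on which $g\neq0$. A half-strip retracts onto its frontier, so we can change $\nu$ inside these neighbourhoods to get a cylindrical field $\mu$ which is nowhere tangent to $a$. (This pushes each zero of $\bar\nu$ off the positive end.) We still have $\omega(a_r,\mu)>0$ wherever $g=0$. For a constant $c$,
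  \[e^{-r}\omega(a_r,\mu+cg\,a_s)=e^{-r}\omega(a_r,\mu)+cg^2,\]
  which is positive everywhere if $c$ is large. The field $\mu+cg\,a_s$ has the same normal component as $\mu$, so it is the field we want.
\end{proof}

\begin{lma}\label{lma:stripes}
  After modifying $a$, the zero set of $g$ is $\RR\times F$ for a finite set $F\subset C$, and $g_s\neq0$ along it.
\end{lma}
\begin{proof}
  Normalise the field from Lemma \ref{lma:field}. Fix $R>2\sup|g|$ and take $u=(R/n)\sin(ns)$, where $s$ is an angular coordinate and $n$ is a large integer. Since $u_r=0$, the error term in \eqref{eq:corr} is $u$ times a smooth function of $(r,s,u,u_s)$. Both $u_s$ and $uu_{ss}$ are bounded independently of $n$, so
  \[g^{a^u}=g+R\cos(ns)+O(1/n),\qquad \partial_sg^{a^u}=-Rn\sin(ns)+O(1).\]
  For large $n$, we have $|\cos(ns)|\leq 2/3$ at every zero of $g^{a^u}$, and so $\partial_sg^{a^u}\neq0$ there. The zero set is therefore a finite covering of the $r$-axis. In other words, it is a finite union of disjoint graphs $s=\sigma_j(r)$, and each $\sigma_j$ is constant on the ends.

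  Straighten these graphs by a reparametrisation $(r,s)\mapsto(r,\phi_r(s))$, where $\phi_r$ is a family of diffeomorphisms of $C$ which is isotopic to the identity and constant on each end. The effect on $g$ is to compose it with this reparametrisation and multiply it by a positive function.
\end{proof}

\subsection{Flowing along a concordance}

\begin{lma}\label{lma:flow}
  Let $a$ be as in Lemma \ref{lma:stripes}. There is a smooth function $H$ on $\RR\times M$, zero for $t\ll0$ and independent of $t$ for $t\gg0$, such that along $a$ the Liouville field $Z$ of $\lambda+dH$ is a positive multiple of $a_r$. Moreover, $dt(Z)>0$ when $|t|$ is large.
\end{lma}
\begin{proof}
  Define
  \[G(r,s)=\int_{-\infty}^re^\rho g(\rho,s)\,d\rho.\]
  On each line $\RR\times\{s\}$ with $s\notin F$, the function $g$ has constant sign. On each line with $s\in F$, it vanishes and $g_s$ has constant sign. So $G$ has the same sign as $g$ everywhere, and it too vanishes to exactly first order along $\RR\times F$. Hence $\varphi=G/(e^rg)$ extends to a smooth positive function on $\RR\times C$.

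  Put $v=\varphi\,a_r$, and consider the section
  \[\theta=\iota_v\omega-\lambda\]
  of $a^*T^*(\RR\times M)$. On the negative end $G=e^rg$, so $v=\partial_t$ and $\theta=0$. On the positive end $G-e^rg$ is independent of $r$, so $\varphi=1+e^{-r}b(s)$ for a smooth function $b$. Thus $\theta=b(s)\alpha$ there, which is translation-invariant and annihilates $\partial_t$.

  The pullback of $\theta$ to $\RR\times C$ is $G\,ds-a^*\lambda$. This is closed, because $d(G\,ds)=a^*\omega$, and it vanishes on the negative end. It therefore equals $dh$ for a function $h$ which vanishes on the negative end. On the positive end, $h$ is independent of $r$.

  Choose a tubular neighbourhood of $a$ which is translation-invariant on the ends. On it, take the function which is affine on each fibre, with value $h$ at the origin and derivative given by $\theta$, and cut it off away from $a$. We get a function $H$ with the required behaviour on the ends, such that $dH=\theta$ at every point of $a$. So $\lambda+dH=\iota_v\omega$ at these points, which means that $Z=v$ there.

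  For $t\ll0$ we have $Z=\partial_t$. For $t\gg0$, the form $dH$ is translation-invariant, while $\omega$ scales by $e^t$. So $Z=\partial_t+O(e^{-t})$.
\end{proof}

\begin{thm}\label{thm:conc}
  Let $W_0$ be a 4-dimensional Weinstein domain, and let $L_-,L_+\subset\partial W_0$ be smoothly concordant links. Attach 2-handles to $W_0$ along $L_-$. If all the framings are sufficiently negative, then the result has a Weinstein structure which embeds symplectically in a Liouville domain $W_+$, where $W_+$ is diffeomorphic to $W_0$ with 2-handles attached along $L_+$ for some choice of framings.
\end{thm}
\begin{proof}
  Let $M=\partial W_0$, so that $\RR\times M$ is the complement of the skeleton in the completion of $W_0$. Apply Lemmas \ref{lma:stripes} and \ref{lma:flow} to the concordance. The new ends $k_\pm$ are isotopic to $L_\pm$, and $\lambda+dH$ extends to a Liouville form on the whole completion. For large $T$, let $V_\pm$ be the compact domain bounded by $\{\pm T\}\times M$. Both are Liouville domains for $\lambda+dH$, both are diffeomorphic to $W_0$, and $V_-$ is a rescaled copy of the Weinstein domain $W_0$.

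  The field $Z$ crosses $\partial V_-$ and $\partial V_+$ transversely outwards, so a flow line meets each of them at most once. The flow lines which start on $k_-\subset\partial V_-$ run along the concordance and reach $k_+\subset\partial V_+$ in finite time. Following the flow therefore gives a diffeomorphism $\Pi\colon U_-\to U_+$ between small tubular neighbourhoods of $k_-$ and $k_+$. It is a contactomorphism, because the flow rescales the Liouville form and $Z$ lies in the kernel of that form.

  Choose a Legendrian link $\Lambda\subset U_-$ which is smoothly isotopic to $k_-$ within $U_-$. By stabilising inside $U_-$, we can give its components any sufficiently negative contact framings. The link $\Pi(\Lambda)$ is Legendrian and smoothly isotopic to $k_+$. Let $W_+$ be the result of attaching handles to $V_+$ along $\Pi(\Lambda)$, as in (H1).

  The cores of these handles, together with the flow lines from $\Lambda$ to $\Pi(\Lambda)$, form disjoint smooth discs with boundary $\Lambda$. They are tangent to the Liouville field, and the Liouville form vanishes on them, so they are Lagrangian. Now apply (H2) to $V_-$ and these discs.
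\end{proof}

\subsection{Mazur manifolds}

Let $W_0=\natural^m(S^1\times B^3)$ with its standard Weinstein structure. Let $L_0\subset\partial W_0$ be the standard $m$-component link which runs once over each 1-handle. For $m=1$, the next lemma is due to Yildiz \cite{Yildiz} and to Davis, Nagel, Park and Ray \cite{DNPR}.

\begin{lma}\label{lma:bulb}
  A link $L\subset\partial W_0$ whose components are freely homotopic to those of $L_0$ is smoothly concordant to $L_0$.
\end{lma}
\begin{proof}
  The trace of a generic homotopy is a union of immersed cylinders $A_1,\ldots,A_m$ in $\RR\times\partial W_0$, with finitely many transverse double points. Let $S_j$ be the belt sphere of the $j$th 1-handle. For large $t$ the spheres $\{t\}\times S_j$ are pairwise disjoint, and each of them meets $\bigcup A_i$ in a single transverse point, which lies on $A_j$.

  Given a double point with one sheet in $A_j$, join it to one of these spheres by an embedded arc in $A_j$ which starts in that sheet and avoids the other double points. Tube the other sheet into the sphere along this arc. This removes the double point and creates no new ones. The domain changes by a connected sum with a sphere, so it is still a union of cylinders. Repeat, using larger values of $t$.
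\end{proof}

\begin{thm}\label{thm:mazur}
  Let $L$ be as in Lemma \ref{lma:bulb}. For all sufficiently negative framings, the contractible manifold obtained by attaching 2-handles to $\natural^m(S^1\times B^3)$ along $L$ has a Weinstein structure which embeds symplectically in $\RR^4$.
\end{thm}
\begin{proof}
  Apply Theorem \ref{thm:conc} with $L_-=L$ and $L_+=L_0$. The handles attached along $L_0$ cancel the 1-handles for any choice of framings, so $W_+$ is diffeomorphic to $B^4$. By (H3), it embeds symplectically in $\RR^4$.
\end{proof}

\begin{cor}\label{cor:hyperbolic}
  Infinitely many pairwise non-homeomorphic hyperbolic integral homology spheres embed in $\RR^4$ as hypersurfaces of contact type.
\end{cor}
\begin{proof}
  By a theorem of Myers \cite{Myers}, every free homotopy class of loops in a closed orientable 3-manifold contains a knot with hyperbolic complement. Take such a knot $K$ generating $H_1(S^1\times S^2)$. By Theorem \ref{thm:mazur}, all sufficiently negative integral surgeries on $K$ bound contractible convex domains in $\RR^4$. By Thurston's Dehn surgery theorem, all but finitely many of these surgeries are hyperbolic, and their volumes converge to that of the knot complement from strictly below. So infinitely many of them are distinct.
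\end{proof}

\section{Homology of convex domains in four-space}\label{sct:r4}

\subsection{Input from Floer theory}

We use monopole Floer cohomology $\HM^*$ with coefficients in $\FF=\ZZ/(2)$ \cite{KM}. It is a direct sum over $\mathrm{Spin}^c$ structures, and it carries an action of the exterior algebra on $H_1/\mathrm{Tors}$. A cobordism $X$ with $\partial X=Y_+\sqcup-Y_-$ and a $\mathrm{Spin}^c$ structure $\spc$ give a map
\[\Phi_{X,\spc}\colon\HM^*(Y_+,\spc|_{Y_+})\to\HM^*(Y_-,\spc|_{Y_-}).\]
Taubes \cite{Taubes} identifies $\HM^*(Y)$ with the embedded contact homology of any nondegenerate contact form on $Y$. Let $c(Y)$ be the class of the empty set of Reeb orbits. We need two facts.
\begin{enumerate}
\item[(F1)] The class $c(Y)$ lies in a single $\mathrm{Spin}^c$ summand, and it is nonzero for the standard $S^3$. It is annihilated by $H_1(Y)$. This is because Taubes's isomorphism respects the action of $H_1$ \cite[Part V]{Taubes}, and there are no nonempty holomorphic curves in a symplectisation without positive ends.
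\item[(F2)] Suppose that $X$ has a symplectic form $d\lambda$, where $\lambda$ restricts to positive nondegenerate contact forms on $Y_\pm$. Then
  \[\sum_\spc\Phi_{X,\spc}(c(Y_+))=c(Y_-),\]
  where the sum is over all $\mathrm{Spin}^c$ structures on $X$ \cite[Theorem 1.9 and the remarks following it]{HT}.
\end{enumerate}
We also need a standard computation with reducible solutions.

\begin{lma}\label{lma:reducible}
  Let $Q$ be a connected cobordism from $S^3$ to $S^3$ with $b_2(Q)=0$, and let $\gamma_1,\ldots,\gamma_m$ be a basis of $H_1(Q)/\mathrm{Tors}$. For every $\mathrm{Spin}^c$ structure on $Q$, the cobordism map with $\gamma_1\wedge\cdots\wedge\gamma_m$ inserted is an isomorphism of $\HM^*(S^3)$.
\end{lma}
\begin{proof}
  We consider the dual map on homology. Since $c_1$ is torsion, $\sigma(Q)=0$ and $\chi(Q)=-2m$, its degree is $(c_1^2-2\chi-3\sigma)/4-m=0$. The inclusion of $\HM_*(S^3)=\FF[U]$ in $\overline{HM}_*(S^3)=\FF[U,U^{-1}]$ commutes with cobordism maps, so it suffices to show that the map on $\overline{HM}_*$ is an isomorphism.

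  This map counts reducible solutions. As $b^+(Q)=0$, the underlying connections form a regular moduli space, which is a copy of the torus $H^1(Q;\RR)/H^1(Q;\ZZ)$. The inserted class is pulled back from this torus, where it is Poincar\'e dual to a point. So we are counting points in the projectivised kernel of the Dirac operator of a single generic connection, with asymptotic conditions for which the complex index is one. The count is one, exactly as in the case $m=0$ treated in \cite[Section 39]{KM}.
\end{proof}

\subsection{Acyclicity}

\begin{thm}\label{thm:acyclic}
  A convex domain $W\subset\RR^4$ with $b_1(W)=0$ has the integral homology of a point.
\end{thm}
\begin{proof}
  Let $Y=\partial W$. After a small perturbation of $Y$, the contact form $\alpha$ is nondegenerate. Let $X$ be the exterior of $W$ in a large irrational ellipsoid. By Lemma \ref{lma:r4}, we have $H_2(X)=0$, and
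  \begin{itemize}
  \item $H^1(X)\to H^1(Y)$ is an isomorphism,
  \item $H_1(Y)\to H_1(X)$ is surjective,
  \item $H^2(X)\to H^2(Y)$ is injective.
  \end{itemize}
  By the first property, the closed form $\lambda_0|_Y-\alpha$ extends to a closed form $\eta$ on $X$, which we may take to vanish near the outer boundary $S^3$. So (F2) applies to $\lambda_0-\eta$, and
  \begin{equation}\label{eq:nat}
    \sum_\spc x_\spc=c(Y),\qquad\mbox{where }x_\spc=\Phi_{X,\spc}(c(S^3)).
  \end{equation}

  Let $Q=X\cup_Y(-X)$, a cobordism from $S^3$ to $S^3$, and let $m=b_1(X)$. By the second property and Mayer-Vietoris, $H_1(Q)\cong H_1(X)$, and there are loops $\gamma_1,\ldots,\gamma_m$ in $Y$ which form a basis of $H_1(Q)/\mathrm{Tors}$. We have $b_3(X)=1$, so $\chi(X)=-m$ and $\chi(Q)=-2m$. By Poincar\'e duality, $b_2(Q)=0$.

  Fix $\spc$ on $X$, and use the same structure on $-X$. Since $H^1(X)\to H^1(Y)$ is surjective, these glue to a unique $\mathrm{Spin}^c$ structure on $Q$. By the composition law \cite[Section 26]{KM} and Lemma \ref{lma:reducible},
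  \[\Phi_{-X,\spc}(\gamma_1\cdots\gamma_m\cdot x_\spc)\neq0.\]
  Hence $\gamma_1\cdots\gamma_m\cdot x_\spc\neq0$, and in particular $x_\spc\neq 0$, for {\em every} $\spc$.

  By the third property, the classes $x_\spc$ lie in distinct $\mathrm{Spin}^c$ summands of $\HM^*(Y)$. Comparing \eqref{eq:nat} with (F1), we see that $X$ has only one $\mathrm{Spin}^c$ structure. So $H^2(X)=0$, and $H_1(X)$ is torsion-free. For this unique structure, $x_\spc=c(Y)$ is annihilated by $H_1(Y)$, which forces $m=0$.

  Therefore $H^2(W)\cong H_1(X)=0$. By the universal coefficient theorem, $H_1(W)$ is torsion-free and $b_2(W)=0$; in particular $H_1(W)=0$. The group $H_2(W)$ is a summand of $H_2(Y)\cong H^1(Y)$, so it is torsion-free and hence zero. Finally, $H_3(W)=0$ by Lemma \ref{lma:r4}.
\end{proof}

\section{The Markov inequality}\label{sct:cp2}

\subsection{Standing notation}

Let $W_1,\ldots,W_N\subset\cp{2}$ be disjoint, smoothly embedded rational homology balls. Write $Y_i=\partial W_i$, $|H_1(Y_i)|=p_i^2$, $W=\coprod W_i$ and $Y=\coprod Y_i$, and let $V$ be the complement of the interior of $W$. Let $h$ be the hyperplane class, and let $\Delta$ be its order in $H^2(W)$.

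\begin{dfn}
  A closed, connected, oriented surface in $\cp{2}$ is {\em genus-minimising} if it has degree $k\geq1$ and genus $(k-1)(k-2)/2$.
\end{dfn}

\subsection{A surface in the complement}

For Weinstein domains, a result like the following is proved by Mark and Tosun \cite{MT2}. Our argument cuts a Donaldson hypersurface along $Y$, and closes it up as in the construction of open books by Giroux and Mohsen \cite{Giroux}.

\begin{lma}\label{lma:surface}
  If the $W_i$ are convex, then there is a genus-minimising surface disjoint from $W$.
\end{lma}
\begin{proof}
  By Lemma \ref{lma:cp2}, $\omega$ has a primitive $\lambda$ near $W$ whose Liouville field points outwards. Enlarge $W$ slightly using this field. It then suffices to find a surface in $V\cup([-\epsilon,0]\times Y)$, where $[-\epsilon,\epsilon]\times Y$ is a thin collar on which $\lambda=e^t\alpha$. Choose a compatible almost complex structure which, on the collar, preserves $\xi=\ker\alpha$ and sends $\partial_t$ to the Reeb field.

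  Scale $\omega$ so that $-i\omega$ is the curvature of a Hermitian line bundle $\mathcal{L}$. As $H_1(W)$ is finite, for sufficiently divisible $k$ there is a unit section $\tau$ of $\mathcal{L}^k$ over $W$ and the collar with $\nabla\tau=-ik\lambda\tau$. On the collar, the section $\sigma_0=e^{-k(e^t-1)}\tau$ satisfies
  \begin{equation}\label{eq:sigma0}
    \nabla\sigma_0=-ke^t(dt+i\alpha)\sigma_0.
  \end{equation}
  So it is holomorphic, and its derivative vanishes on $\xi$. Cut it off in the region $\epsilon/2\leq t\leq\epsilon$, where it is exponentially small in $k$, and extend it by zero over the rest of $V$.

  Measure derivatives using the metric associated to $k\omega$. There are constants $C,\eta>0$ and, for all large $k$, sections $\sigma$ of $\mathcal{L}^k$ over $\cp{2}$ such that:
  \begin{enumerate}
  \item[(i)] $|\sigma|+|\nabla\sigma|+|\nabla\nabla\sigma|\leq C$ and $|\bar\partial\sigma|\leq Ck^{-1/2}$;
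  \item[(ii)] $|\partial\sigma|\geq\eta$ wherever $|\sigma|\leq\eta$;
  \item[(iii)] the restriction of $\partial\sigma$ to $\xi$ has norm at least $\eta$ at every point of $Y$ where $|\sigma|\leq\eta$.
  \end{enumerate}
  Here (i) and (ii) are Donaldson's theorem \cite{Donaldson}, and (iii) is Mohsen's theorem on transversality along the complex tangencies of a real hypersurface \cite{Mohsen}. Each of (ii) and (iii) is achieved by an arbitrarily small perturbation and survives smaller ones, so they can be achieved together.

  Let $\sigma'=\sigma+\sigma_0$, so that $|\bar\partial\sigma'|=O(k^{-1/2})$. At a zero of $\sigma'$ we have $|\sigma_0|=|\sigma|\leq C$. So for large $k$ there are no zeros with $t\leq-k^{-3/4}$. We claim that $|\partial\sigma'|\geq\eta/2$ at every zero, when $k$ is large.
  \begin{itemize}
  \item Outside the collar, and where $t\geq k^{-3/4}$, both $\sigma_0$ and $\nabla\sigma_0$ tend to zero uniformly. The claim follows from (ii).
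  \item Suppose that $|t|\leq k^{-3/4}$ and $|\sigma|\leq\eta/2$. The point is within distance $O(k^{-1/4})$ of $Y$. The claim follows from (i) and (iii), because $\nabla\sigma_0$ vanishes on $\xi$.
  \item Suppose that $|t|\leq k^{-3/4}$ and $|\sigma|\geq\eta/2$. Then $|\sigma_0|\geq\eta/2$, so by \eqref{eq:sigma0} the norm of $\partial\sigma_0$ is at least a constant times $k^{1/2}$. The claim follows because $|\partial\sigma|\leq C$.
  \end{itemize}
  Thus $|\partial\sigma'|>|\bar\partial\sigma'|$ along the zero set, which is therefore a closed symplectic surface. Along $t=-\epsilon$, the section $\sigma'$ is homotopic through nonvanishing sections to $\tau$, and $\tau$ extends over $W$ without zeros. So the surface has degree $k$. Its components are disjoint and have positive degree, so there is only one. The adjunction formula gives its genus.
\end{proof}

\subsection{The Hilbert function}

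By excision and duality, the exact sequence of the pair $(\cp{2},V)$ reads
\[0=H^1(W)\to H_2(V)\to H_2(\cp{2})\to H^2(W).\]
So $H_2(V)$ is infinite cyclic, generated by a class of degree $\Delta$. Choose $e\in H^2(V)$ which evaluates to $1$ on this class; over $\QQ$ we have $e=h/\Delta$. Let $\spc_0$ be the $\mathrm{Spin}^c$ structure on $\cp{2}$ with $c_1=3h$, and put $\spc_j=\spc_0|_V+je$ for $j\in\ZZ$. Over $\QQ$,
\[c_1(\spc_j)=x_jh,\qquad x_j=3+\frac{2j}{\Delta}.\]

\begin{dfn}
  The {\em Hilbert function} of $V$ is
  \[F(j)=\frac{x_j^2-1}{8}+\frac12\sum_{i=1}^Nd(Y_i,\spc_j|_{Y_i}),\]
  where $d$ is the correction term of Ozsv\'ath and Szab\'o \cite{OS1}.
\end{dfn}

We use the following properties of correction terms.
\begin{enumerate}
\item[(D1)] For rational homology spheres, $d$ is additive under connected sum and changes sign with the orientation. It vanishes if the $\mathrm{Spin}^c$ structure extends over a rational homology ball. If $E$ is negative definite and $\partial E$ is a rational homology sphere, then $c_1(\spc)^2+b_2(E)\leq 4d(\partial E,\spc)$ \cite{OS1}.
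\item[(D2)] Suppose that $E$ is negative semidefinite, that $\partial E$ is connected and has standard $HF^\infty$, and that $H^1(E)\to H^1(\partial E)$ is zero. If $\spc$ is torsion on $\partial E$, then
  \[c_1(\spc)^2+b_2^-(E)\leq4d_b(\partial E,\spc)+2b_1(\partial E),\]
  where $d_b$ is the bottom correction term \cite[Theorem 9.15]{OS1}. The invariant $d_b$ is additive under connected sum, and it equals $d$ for rational homology spheres \cite{LR}.
\item[(D3)] Let $P$ be the boundary of the disc bundle of Euler number $n>2g$ over a surface $\Sigma$ of genus $g$. Let $\spc$ be a $\mathrm{Spin}^c$ structure on the disc bundle with $|\langle c_1(\spc),\Sigma\rangle|\leq n-2g$. Then $P$ has standard $HF^\infty$, and
  \[d_b(-P,\spc)=\frac14\left(1-\frac{\langle c_1(\spc),\Sigma\rangle^2}{n}\right)-g.\]
  Indeed, $P$ is $n$-surgery on the genus $g$ Borromean knot in $\#^{2g}(S^1\times S^2)$. In this range, the large surgery formula \cite{OS2,OS3} identifies $HF^+(P,\spc)$ with $HF^+(\#^{2g}(S^1\times S^2))$, shifted in degree by $(c_1(\spc)^2-1)/4$. See also \cite{BCG,BHL}.
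\end{enumerate}

\begin{lma}\label{lma:positive}
  We have $F(0)=1$, and $F(j)\geq0$ for all $j$.
\end{lma}
\begin{proof}
  The structure $\spc_0$ extends over each $W_i$, so $F(0)=(9-1)/8=1$. Remove from $V$ neighbourhoods of $N-1$ arcs which connect up its boundary components, and reverse the orientation. The result is negative definite, has $b_2=1$, and has boundary $Y_1\#\cdots\#Y_N$. By (D1), $1-x_j^2\leq4\sum d(Y_i,\spc_j)$, which says that $F(j)\geq0$.
\end{proof}

\begin{lma}\label{lma:vanishing}
  Suppose that the interior of $V$ contains a genus-minimising surface $\Sigma$. Then $F(j)=0$ for $-3\Delta<j<0$.
\end{lma}
\begin{proof}
  Let $k$ be the degree of $\Sigma$, let $g$ be its genus, and let $n=k^2$, so that $n-2g=3k-2$. For $j$ in the given range we have $|x_j|<3$. The integer $\langle c_1(\spc_j),\Sigma\rangle=x_jk$ has the same parity as $\Sigma\cdot\Sigma$, and hence as $3k$. So $|x_jk|\leq3k-2$, and (D3) applies to the boundary $P$ of a tubular neighbourhood of $\Sigma$. It gives
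  \[d_b(-P,\spc_j)=\frac{1-x_j^2}{4}-g.\]
  Remove this tubular neighbourhood from $V$, together with neighbourhoods of $N$ arcs joining it to the $Y_i$. We get a manifold $E$ with
  \[\partial E=-(P\#Y_1\#\cdots\#Y_N),\qquad b_1(\partial E)=2g.\]
  Since the $W_i$ are rational balls, $E$ has the rational homology of $\cp{2}\setminus\Sigma$, so $b_1(E)=0$. Any 2-cycle in $E$ misses $\Sigma$, so it is nullhomologous in $\cp{2}$. The intersection form of $E$ is therefore zero. In particular, $b_2^-(E)=0$ and $c_1(\spc_j|_E)^2=0$. Now (D2) gives
  \[0\leq4\left(\frac{1-x_j^2}{4}-g-\sum_id(Y_i,\spc_j)\right)+4g=-8F(j).\]
  Together with Lemma \ref{lma:positive}, this shows that $F(j)=0$.
\end{proof}

\subsection{Counting zeros}

\begin{thm}\label{thm:smooth}
  Let $W_1,\ldots,W_N\subset\cp{2}$ be disjoint, smoothly embedded rational homology balls whose complement contains a genus-minimising surface. Then
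  \[\sum_{i=1}^N(p_i^2-1)\geq3(\Delta-1).\]
  Equality holds if and only if $\Delta=\prod p_i$ and, after inserting or deleting entries equal to $1$, the $p_i$ form a Markov triple.
\end{thm}
\begin{proof}
  Consider the polynomial
  \[R(z)=(1-z)^3\prod_{i=1}^N\left(1+z+\cdots+z^{p_i^2-1}\right)=\sum_{l=0}^\rho R_lz^l,\]
  which has $R_0=1$ and degree $\rho=3+\sum(p_i^2-1)$. It is divisible by $(1-z)^3$ and by each $1-z^{p_i^2}$. The structure $\spc_j|_{Y_i}$ depends only on $j$ modulo $p_i^2$, so $F$ is the sum of a quadratic polynomial and functions of periods $p_1^2,\ldots,p_N^2$. Hence
  \begin{equation}\label{eq:rec}
    \sum_{l=0}^\rho R_lF(j-l)=0\qquad\mbox{for all }j\in\ZZ.
  \end{equation}
  If $\rho<3\Delta$, then \eqref{eq:rec} with $j=0$ and Lemma \ref{lma:vanishing} give $F(0)=0$, contrary to Lemma \ref{lma:positive}. So $\rho\geq3\Delta$, which is the stated inequality.

  Suppose that $\rho=3\Delta$. Then $F(j)=0$ for $-\rho<j<0$, so for $j\geq 1$ the terms of \eqref{eq:rec} with $l>j$ vanish. It follows that
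  \[\sum_{j\geq0}F(j)z^j=\frac{1}{R(z)}.\]
  Let $N'$ be the number of indices with $p_i>1$. The coefficient of $z$ on the right is $3-N'$. As $F(1)\geq0$, we get $N'\leq3$.

  Since $F(j)\sim j^2/(2\Delta^2)$, the left-hand side is asymptotic to $\Delta^{-2}(1-z)^{-3}$ as $z$ increases to $1$. The right-hand side is asymptotic to $(\prod p_i)^{-2}(1-z)^{-3}$. Therefore $\Delta=\prod p_i$. Insert or delete entries equal to $1$ so that there are exactly three $p_i$. The equation $\rho=3\Delta$ now reads
  \[p_1^2+p_2^2+p_3^2=3p_1p_2p_3.\]
  Conversely, this equation and $\Delta=p_1p_2p_3$ give $\rho=3\Delta$.
\end{proof}

\begin{thm}\label{thm:inequality}
  The conclusions of Theorem \ref{thm:smooth} hold for every collection of disjoint convex rational balls in $\cp{2}$.
\end{thm}
\begin{proof}
  Lemma \ref{lma:surface} provides the genus-minimising surface.
\end{proof}

\end{document}
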